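\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}

\title{The rate of convergence of even functions of sums of random vectors
in Kolmogorov distance: the sharp curvature condition}
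\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\bW$ be a standardised sum of $n$ independent random vectors and let $\bZ$ be standard normal. Gaunt and Reinert showed that, for even $g$, the law of $g(\bW)$ approaches that of $g(\bZ)$ at rate $n^{-1}$ for test functions with six bounded derivatives. We obtain this rate in the Kolmogorov distance for smooth $g$ whose level surfaces have five non-vanishing principal curvatures, subject to polynomial growth conditions. The bound is linear in the fourth moments. The summands may be lattice valued and need not be identically distributed. The number five is best possible, since with four curvatures the distance can exceed $cn^{-1}\log\log n$. The bound is applied to non-quadratic rank statistics and to the power divergence family. The proof also gives the conjectured lattice point remainder $O(R^{d-2})$ for smooth, positively curved convex bodies in every dimension $d\geq6$.
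\end{abstract}

\section{Introduction}

In this paper, we ask when the $O(n^{-1})$ bound of Gaunt and Reinert \cite[Theorem 2.4]{gr} for even functions of sums of random vectors remains true for indicator test functions, which are the ones that govern the size of a statistical test. Some condition is needed, since the square of a standardised symmetric binomial variable has atoms of order $n^{-1/2}$. We show that a condition on the curvature of the level surfaces suffices, and we find the exact number of non-vanishing curvatures that it must require.

\subsection{Statistics of the form $g(\bW)$}

Let $X_1,\ldots,X_n$ be independent, centred random vectors in $\R^d$, and put
\[
\bW=\frac1{\sqrt n}\sum_{i=1}^nX_i,\qquad \ell_n=\frac1{n^2}\sum_{i=1}^n\E|X_i|^4 .
\]
We assume that $\ell_n<\infty$ and that $\bW$ has identity covariance. A general covariance matrix is reduced to this case by restricting $g$ to its range and making a linear change of variable. Throughout, $\bZ$ is standard normal in $\R^d$.

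\subsubsection{Examples from complete block designs}

Let $\pi_1,\ldots,\pi_n$ be independent uniform rankings of $r$ treatments, and let
\begin{equation}\label{ranks}
X_{ij}=\sqrt{\frac{12}{r(r+1)}}\Big(\pi_i(j)-\frac{r+1}2\Big).
\end{equation}
Then $|\bW|^2$ is Friedman's statistic. If instead $U_1,\ldots,U_r$ are multinomial counts with positive cell probabilities $p_1,\ldots,p_r$, and $W_j=(U_j-np_j)/\sqrt{np_j}$, then $|\bW|^2$ is Pearson's statistic. It is the case $\lambda=1$ of the power divergence statistic \cite{cr}
\begin{equation}\label{pd}
T_\lambda=\frac2{\lambda(\lambda+1)}\sum_{j=1}^rU_j\bigg[\Big(\frac{U_j}{np_j}\Big)^\lambda-1\bigg],
\end{equation}
which is defined by continuity at $\lambda=0,-1$. In both settings $\bW$ lies in a hyperplane and has identity covariance there, so that $d=r-1$.

\subsubsection{Rates of convergence}

The theorem of \cite{gr}, which builds on \cite{gaunt20}, gives $\E h(g(\bW))-\E h(g(\bZ))=O(n^{-1})$ when $g$ is even with derivatives of polynomial growth and $h$ has six bounded derivatives. The number of moments it needs increases with the growth of $g$. Smooth test function bounds were refined in \cite{gs}, in \cite{gr23} for Friedman's statistic, and in \cite{gaunt22} for $T_\lambda$ with $\lambda>-1$.

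For indicators and identically distributed summands, Esseen \cite{esseen} proved the rate $n^{-d/(d+1)}$ for centred balls. Matthes \cite{matthes} extended it, with one Edgeworth term, to smooth convex bodies of positive curvature. For non-degenerate quadratic forms the rate $n^{-1}$ was reached by Bentkus and G\"otze \cite{bg} for $d\geq9$, and by G\"otze and Zaitsev \cite{gz} for $d\geq5$. For general smooth surfaces we know of no published improvement of Matthes' exponent without an assumption such as Cram\'er's condition. Even for the nearly quadratic statistic $T_\lambda$, $\lambda\neq1$, the published Kolmogorov bounds for $r\geq4$ are $O(n^{-1+\mu})$, with $\mu=6/(7r-3)$ for $r\leq8$ and $\mu=5/(6r-4)$ for $r\geq9$; see \cite{uz,assyl} and the survey in \cite{pu}.

Our main result, Theorem \ref{main}, states that
\begin{equation}\label{intro}
\sup_{z\in\R}|\PP(g(\bW)\leq z)-\PP(g(\bZ)\leq z)|\leq C\ell_n
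\end{equation}
for even $g$ in the class defined in Section \ref{secthm}, whose essential requirement is five non-vanishing principal curvatures. The constant does not depend on the laws of the $X_i$. For $d\geq6$ the class contains every smooth norm with positively curved unit sphere, and every smooth, even, strongly convex function with derivatives of polynomial growth. Theorem \ref{sharp} shows that \eqref{intro} is false with four curvatures. Thus the threshold for general surfaces is one higher than for ellipsoids.

\subsection{Elements of the method}

Convolution with a band-limited kernel splits the problem in two. The smoothed part is a smooth test function problem, and evenness enters only there. The remaining part is local, and is decomposed according to the frequency normal to the level surface. At high frequencies we condition on most of the summands, so that $g$ is nearly quadratic in the rest. We then use G\"otze's symmetrisation \cite{g79} and a comparison with theta series, as in \cite{bg,gz}, while retaining the information that the sum lies in a thin layer around the surface.

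This leads to the average of $\alpha^{1/2}$ over a six-parameter family of lattices in $\R^{12}$, where $\alpha$ is the height function of Eskin, Margulis and Mozes \cite{emm}. One parameter is the frequency, over which we average in the manner of G\"otze and Margulis (see \cite{bghm}). The other five describe the normal direction. For this family the exponent $1/2$ is critical: the usual contraction argument covers every smaller exponent, but does not give a uniform bound at $1/2$. The main point of the proof is a rigidity statement, Lemma \ref{rigid}, which shows that the critical configurations are rare. It lets us reach the exponent $1/2$ with no logarithmic loss.

\subsection{Outline of the paper}

Section \ref{secpre} treats the smoothed problem, Section \ref{seclat} the lattice average and Section \ref{secloc} the local bound. The approximation theorems follow in Section \ref{secthm}, and their sharpness in Section \ref{secsharp}. Section \ref{secapp} contains the applications.

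We write $e(t)=\exp(2\pi it)$ and $\hat f(\xi)=\int f(x)e(-\xi\cdot x)\,dx$. The distance from $x$ to the nearest integer vector is $|x|_\Z$. The positive constants $c,C$, and those implied by $\ll$, $\asymp$ and $O$, depend only on $d$ and on displayed exponents, unless stated otherwise.

\section{General bounds for the Kolmogorov distance between $g(\bW)$ and $g(\bZ)$}

\subsection{Preliminary lemmas}\label{secpre}

With $\varphi$ the density of $\bZ$, the one-term Edgeworth measure is
\[
\mu_n(dw)=\varphi(w)\bigg(1+\frac1{6n^{3/2}}\sum_{i=1}^n\E\big[(X_i\cdot w)^3-3|X_i|^2X_i\cdot w\big]\bigg)dw .
\]
Since $n^{-3/2}\sum\E|X_i|^3\leq(d\ell_n)^{1/2}$, our bounds are trivial unless $\ell_n$ is small.

We first regroup the summands. Divide the vectors $X_i/\sqrt n$ into blocks, each of which is a singleton or has total variance at most $2\ell_n$, and all but at most one of which have total variance at least $\ell_n$. There are at most $n'=\lfloor d/\ell_n\rfloor+1$ blocks, and the fourth moments of the block sums add up to at most $\ell_n+12\ell_n^2n'\ll1/n'$. Take $\sqrt{n'}$ times the block sums, padded with zeros, as $n'$ new summands. This changes neither $\bW$ nor $\mu_n$. It therefore suffices to prove $O(n^{-1})$ bounds when $n$ is large and
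\begin{equation}\label{norm}
\sum_{i=1}^n\E|X_i|^4\leq C_1n,\qquad C_1=C_1(d).
\end{equation}

A \emph{Bernoulli sum of order $N$} is a vector $S=\sum_{i=1}^NE_i\varepsilon_i$, where the $\varepsilon_i$ are independent and uniform on $\{\pm\frac12\}^d$, and the $E_i$ are $d\times d$ matrices with $\|E_i^{\pm1}\|\leq C_0$. The constant $C_0=C_0(d)$ comes from Lemma \ref{decomp}. Fix a real, even Schwartz function $\kappa$ such that $\hat\kappa$ equals $1$ near the origin and is supported in $|\xi|\leq1/(4C_0)$.

\begin{lemma}\label{bern}
Let $S$ be a Bernoulli sum of order $N$ and $\phi(\xi)=\E e(\xi\cdot S)$. Then
\begin{equation}\label{chf}
|\phi(\xi)|\leq\exp\Big(-c\sum_{i=1}^N|E_i^T\xi|_\Z^2\Big),\qquad \PP(|S|\geq t\sqrt N)\ll e^{-ct^2}\quad(t\geq0),
\end{equation}
and, for all $j,\sigma\geq0$,
\begin{equation}\label{dens}
\PP(S\in x+[0,1]^d)+N^{j/2}\|\E D^j\kappa(x-S)\|\ll N^{-d/2}(1+|x|/\sqrt N)^{-\sigma}.
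\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{chf} follow from $|\cos\pi t|\leq\exp(-c|t|_\Z^2)$ and Hoeffding's inequality. On the support of $\hat\kappa$ we have $\phi=e^{-\chi}$, where $\chi\gg N|\xi|^2$, $|\nabla\chi|\ll N|\xi|$, and the higher derivatives of $\chi$ are $O(N)$. Hence $\|D^i\phi\|\ll N^{i/2}e^{-cN|\xi|^2}$ there. Fourier inversion and integration by parts bound the second term of \eqref{dens}. For the first, replace $\kappa$ by a non-negative Schwartz function with spectrum in the same ball that exceeds $1$ on $[-1,1]^d$.
\end{proof}

\begin{lemma}\label{decomp}
Let $Y_1,\ldots,Y_n$ be independent and centred, with $\sum\mathrm{Cov}(Y_i)\geq\frac n2I$ and $\sum\E|Y_i|^4\leq3C_1n$. On a suitable probability space there are a $\sigma$-field $\mathcal H$ and an event $\Omega\in\mathcal H$, with $\PP(\Omega^c)\ll e^{-cn}$, such that on $\Omega$, conditionally on $\mathcal H$, the sum $\sum Y_i$ is a constant plus a Bernoulli sum of order $N=\lfloor cn\rfloor$.
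\end{lemma}

\begin{proof}
Realise $Y_i$ as $\frac12(Y_i'+Y_i'')\pm\frac12a_i$, where $Y_i',Y_i''$ are independent copies, $a_i=Y_i'-Y_i''$, and the signs are independent and fair. For large $C$ the matrix $\sum a_ia_i^T\one(|a_i|\leq C)$ has mean at least $\frac34nI$. By Hoeffding's inequality it is at least $\frac12nI$ on an event $\Omega$ of the required probability.

On $\Omega$, after any $n/(4C^2)$ indices have been deleted, each unit vector $\theta$ still admits an $i$ with $|a_i|\leq C$ and $|\theta\cdot a_i|\geq\frac12$. We can therefore select $N$ disjoint $d$-tuples of such $a_i$, in which each vector is at distance at least $\frac12$ from the span of its predecessors. These are the columns of $E_1,\ldots,E_N$. Let $\mathcal H$ be generated by all the $Y_i',Y_i''$ and the signs that were not selected.
\end{proof}

\begin{lemma}\label{smooth}
Under \eqref{norm}, every Borel function $f$ with $|f|\leq1$ satisfies
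\[
\E(f*\kappa)(\sqrt n\bW)=\int f(\sqrt nw)\,\mu_n(dw)+O(n^{-1}).
\]
\end{lemma}

\begin{proof}
Put $F=f*\kappa$, and let $Y_i$ be independent centred normal vectors with the covariances of the $X_i$. Let $T$ be any sum obtained from $\sum X_i$ by replacing some $X_i$ by $Y_i$ and omitting at most two terms. As $\E|X_i|^2\ll\sqrt n$, Lemma \ref{decomp} applies to $T$, and \eqref{dens} gives $\sup_x\|\E D^jF(x+T)\|\ll n^{-j/2}$. Lindeberg's replacement argument, with $T_i=\sum_{j<i}Y_j+\sum_{j>i}X_j$, now gives
\[
\E F(\sqrt n\bW)=\E F(\sqrt n\bZ)+\frac16\sum_{i=1}^n\E D^3F(T_i)[X_i,X_i,X_i]+O(n^{-1}).
\]
In $\E D^3F(T_i)$, replacing the remaining $X_j$ by $Y_j$ costs $O(n^{-3}\sum\E|X_j|^3)=O(n^{-2})$. Adding $Y_i$ then costs $O(n^{-5/2}\E|X_i|^2)=O(n^{-2})$. By Gaussian integration by parts, the right-hand side is therefore $\int F(\sqrt nw)\mu_n(dw)+O(n^{-1})$. Finally, $\kappa$ is even with integral one, and the second derivatives of the density of $\mu_n$ are bounded in $L^1$. So replacing $F$ by $f$ costs $O(n^{-1})$.
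\end{proof}

\subsection{An average over lattices}\label{seclat}

Let $\Lambda\subset\R^{12}$ be a unimodular lattice. A subspace $V$ is \emph{rational} if it is spanned by vectors of $\Lambda$. Its Pl\"ucker vector is then the wedge product of a basis of $V\cap\Lambda$, and $|V|$ denotes the length of that vector. Put
\[
\alpha_j(\Lambda)=\max_{\dim V=j}|V|^{-1},\qquad\alpha(\Lambda)=\max_{0\leq j\leq12}\alpha_j(\Lambda),
\]
where $\alpha_0=\alpha_{12}=1$. We use the inequality \cite[Lemma 5.6]{emm}
\begin{equation}\label{submod}
|V\cap V'|\,|V+V'|\leq|V|\,|V'|.
\end{equation}
We also use the following standard consequences of Minkowski's theory \cite{cassels}. If $\lambda_i$ are the successive minima, then $\alpha_j\asymp(\lambda_1\cdots\lambda_j)^{-1}\gg1$. For $s\geq1$ we have $\sum_{v\in\Lambda}e^{-|v|^2/s^2}\ll s^{12}\alpha(\Lambda)$. Lastly, $\Lambda=\Gamma\Z^{12}$ for a matrix with $\|\Gamma^{\pm1}\|\ll\alpha(\Lambda)$.

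Write points of $\R^{12}$ as $(h,m,k,l)\in\R^5\times\R\times\R^5\times\R$, so that $\R^{12}=\sH\oplus\R\be_m\oplus\sK\oplus\R\be_l$. For a $5\times5$ matrix $A$, vectors $b,b'\in\R^5$ and $R\geq1$, define
\begin{align*}
u(A,b,b')(h,m,k,l)&=(h,\,m,\,k+Ah+mb,\,l+b'\cdot h),\\
a_R(h,m,k,l)&=(h/R,\,m/R,\,Rk,\,Rl),
\end{align*}
and $u(A)=u(A,0,0)$. Then $u(M+M')=u(M)u(M')$ and $a_Ru(M)a_R^{-1}=u(R^2M)$.

Let $J$ be a diagonal matrix with entries $\pm1$, and put $M_*(z)=(\beta J,y,y)$ for $z=(\beta,y)\in\R\times\R^5$. A $C^2$ map $M=(A,b,b')$ on $[0,1]^6$ is \emph{admissible} if $M(0)=0$, $A$ is affine in $\beta$, the vectors $b,b'$ do not depend on $\beta$, and
\[
\|DM-M_*\|_\infty\leq\epsilon_0,\qquad\|D^2M\|_\infty\leq\epsilon_0 .
\]
Here $\epsilon_0$ is a small absolute constant, fixed in Lemma \ref{dich}. In this subsection $M$ is admissible, and integrals in $z$, $y$ or $\beta$ are over unit cubes.

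\begin{lemma}\label{sl2}
Let $0\neq\omega\in\bigwedge^p(\sH\oplus\sK)$, $q=\min(p,10-p)$ and $0<\gamma<1$. For every $y$,
\[
\int|a_Ru(A(\beta,y))\omega|^{-\gamma}d\beta\ll(1+R^{q\gamma-2})|\omega|^{-\gamma}.
\]
\end{lemma}

\begin{proof}
Write $A=A_0+\beta A_1$. Absorbing $u(A_0)$ into $\omega$ and conjugating by $h\mapsto A_1h$, we may take $A=\beta I$. Then $\Gamma=a_Ru(\beta I)$ is an element of $SL_2(\R)$ acting on $\R^2\otimes\R^5$. The $p$-th exterior power is a direct sum of spaces of binary forms of degrees $i\leq q$, and it suffices to treat one of them.

A binary form is a product of complex linear forms, and its norm is comparable to the product of their norms. By H\"older's inequality, it is enough to prove $\int|\Gamma x|^{-s}d\beta\ll1+R^{s-2}$ for unit $x\in\mathbb C^2$ and $s=i\gamma$. Now $|\Gamma x|\asymp|x_1|/R+R|x_2+\beta x_1|$. This is $\gg1$ if $|x_2|\geq2|x_1|$. Otherwise it is $\gg R^{-1}+R|\beta-\beta_0|$ for some real $\beta_0$. The bound follows in both cases.
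\end{proof}

Write $v\in\bigwedge^j\R^{12}$ as $v_0+\be_m\wedge v_m+\be_l\wedge v_l+\be_m\wedge\be_l\wedge v_{ml}$, with components in $\bigwedge(\sH\oplus\sK)$. Let $\iota_{b'}$ denote contraction with the linear form $b'\cdot h$, and regard $b$ as an element of $\sK$. Then
\begin{equation}\label{action}
\begin{split}
u(0,b,b')v&=(v_0+b\wedge v_m)+\be_m\wedge v_m+\be_m\wedge\be_l\wedge(v_{ml}+\iota_{b'}v_m)+\be_l\wedge\omega(y),\\
\omega(y)&=v_l+\iota_{b'}v_0-b\wedge v_{ml}-b\wedge\iota_{b'}v_m .
\end{split}
\end{equation}
In particular,
\begin{equation}\label{lower}
|a_Ru(M(z))v|\geq R\,|a_Ru(A(z))\omega(y)|.
\end{equation}

\begin{lemma}\label{dich}
If $\epsilon_0$ is small enough, then each decomposable unit vector $v\in\bigwedge^j\R^{12}$, $1\leq j\leq11$, satisfies one of the following for all $0<\gamma<2/3$ and $R\geq1$:
\[
\text{\rm(i)}\ \int|a_Ru(M(z))v|^{-\gamma}dz\ll R^{-\gamma};\qquad\text{\rm(ii)}\ \int|\omega(y)|^{-\gamma}dy\ll1 .
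\]
Consequently, with $q_6=4$ and $q_j=3$ for $j\neq6$,
\begin{equation}\label{contract}
\int|a_Ru(M(z))v|^{-\gamma}dz\ll R^{-\gamma}+R^{q_j\gamma-2}.
\end{equation}
\end{lemma}

\begin{proof}
The last assertion follows from the first, \eqref{lower} and Lemma \ref{sl2}.

Call a real function on a cube \emph{good} if, uniformly for $f$ in a $C^2$-neighbourhood of it, the set $\{|f|\leq\eta\}$ has measure $O(\eta^{2/3})$. Non-zero constants are good, as are functions with a non-zero constant partial derivative. A quadratic polynomial whose Hessian has rank at least two is also good. To see this, let $\partial_1,\partial_2$ be orthogonal eigendirections with non-zero eigenvalues. The set where $|\partial_1f|,|\partial_2f|\leq\tau$ has measure $O(\tau^2)$. Since $\partial_if$ is monotone in direction $i$, the set where $|\partial_if|>\tau$ and $|f|\leq\eta$ has measure $O(\eta/\tau)$. Take $\tau=\eta^{1/3}$.

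A multivector has \emph{weight} $w$ if $a_R$ multiplies it by $R^w$. The maps $u(M)-I$ raise weights. The decomposable unit vectors form a compact set, so it suffices to show the following for $M=M_*$ and each $v$: either a coordinate of $u(M_*(z))v$ of positive weight is good, or a linear functional of $\omega(y)$ is good. Let $V$ be the subspace represented by $v$.

Suppose first that $v_m=0$. Then $\omega(y)$ is affine, and we are done unless it vanishes identically. In that case $v_l=0$ and $\iota_yv_0=y\wedge v_{ml}$ for all $y$. If $v_{ml}=0$, this gives $V\subset\sK$. If $v_{ml}\neq0$, then $\be_l\wedge v_{ml}$ represents $V\cap\{m=0\}$. Hence $\be_l\in V$, so $v_0=0$, and then $V\supset\sK\oplus\R\be_l$. In both cases $v$ has positive weight and is fixed by every $u(M)$.

Now suppose that $v_m\neq0$. It represents a subspace $V_m$ of $\sH\oplus\sK$. Let $p$ be the dimension of the projection of $V_m$ on $\sH$, and let $q=\dim(V_m\cap\sK)$. We apply $u(\beta J)$ to \eqref{action}.
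\begin{itemize}
\item If $q\geq p+2$, the part of $\be_m\wedge u(\beta J)v_m$ of weight $q-p-1$ is a non-zero constant.
\item If $p=0$ and $q\leq1$, the term $y\wedge v_m$ gives a coordinate of weight $j$ with a non-zero constant partial derivative.
\item If $q=5$ and $p\geq4$, the term $\be_m\wedge\be_l\wedge\iota_yv_m$ does the same, with weight $6-p$.
\end{itemize}
In the remaining cases $p\geq1$, $q\leq4$ and $(p,q)\neq(1,4)$. Write $y_\sH,y_\sK$ for $y$ placed in $\sH$ or in $\sK$. The quadratic part of $\omega$ satisfies
\[
|y_\sK\wedge\iota_yv_m|\geq|v_m|\operatorname{dist}(y_\sH,V_m^\perp)\operatorname{dist}(y_\sK,V_m).
\]
The two distances are non-zero seminorms in $y$, with kernels of dimensions $5-p$ and $q$. If no functional of $\omega$ had Hessian of rank at least two, the left-hand side would be the square of a linear form. That would force both kernels to be hyperplanes, which is the excluded case $(p,q)=(1,4)$.
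\end{proof}

At $\gamma=1/2$ the bound \eqref{contract} decays unless $j=6$. The next lemma shows that two subspaces can fail to show decay only if the lattice contains a very special vector.

\begin{lemma}\label{rigid}
There is an absolute positive integer $C_2$ with the following property. Let $H\geq2$ and $\delta\leq H^{-C_2}$, and suppose that $\alpha(\Lambda)\leq H$, $\|D^2M\|_\infty\leq\delta$ and $R^{-2}\leq\delta$. Suppose that two distinct six-dimensional rational subspaces $V_1,V_2$ have Pl\"ucker vectors satisfying
\[
|v_i|\leq H,\qquad\int|a_Ru(M(z))v_i|^{-1/2}dz\geq H^{-1}.
\]
Then $\Lambda$ contains a non-zero vector $(h,m,k,l)$ of length at most $H^{C_2}$ with $|h|+|m|\leq\delta H^{C_2}$.
\end{lemma}

\begin{proof}
The exponents $C$ below are absolute, and $C_2$ is chosen larger than all of them. Call a quantity \emph{small} if it is $O(H^C\delta)$. Let $V$ be either subspace, with unit Pl\"ucker vector $v$. Its integral is at least $H^{-3/2}$. This excludes alternative (i) of Lemma \ref{dich}, so (ii) holds.

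Put $\Theta(z)=R^5|a_Ru(A(z))\omega(y)|/|\omega(y)|$ and $\Theta_*(y)=\min_\beta\Theta(\beta,y)$. Then $\Theta_*\gg1$, and Lemma \ref{sl2} gives $R^2\int\Theta^{-2/5}d\beta\ll1$. By \eqref{lower}, H\"older's inequality and (ii) with $\gamma=3/5$,
\[
H^{-3/2}\ll\int|\omega(y)|^{-1/2}\Theta_*(y)^{-1/10}dy\ll\Big(\int\Theta_*^{-3/5}dy\Big)^{1/6}.
\]
Using (ii) again, we find a set $Y$ of measure at least $H^{-C}$ on which $\Theta_*\leq H^C$ and $|\omega|\geq H^{-C}$. For $y\in Y$ and the minimising $\beta$, every coordinate of $u(A(z))\omega(y)$ of weight at least $-3$ is small. The only other coordinate is the one along $\bigwedge^5\sH$, which therefore has modulus at least $H^{-C}$. By \eqref{action}, and because $\bigwedge^6\sH=0$, it equals the same coordinate of $v_l$. Thus $V$ is a graph over the variables $(h,l)$:
\[
k=Bh+l\mathsf p,\qquad m=\mathsf q\cdot h+sl,\qquad\|B\|,|\mathsf p|,|\mathsf q|,|s|\leq H^C.
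\]

The vector $u(A)\omega$ represents the plane of all $(h,k+Ah+mb)$ with $(h,m,k,l)\in V$ and $l=-b'\cdot h$. This plane is the graph of the matrix
\[
A+B-\mathsf p\,b'^T+b\,\mathsf q^T-s\,b\,b'^T,
\]
which is therefore small at the points just described. It stays small when $M$ is replaced by its linear part at $0$. So we now take $A=\beta A_1+A_2(y)$, with $A_2,b,b'$ linear in $y$ and $b,b'$ close to the identity map.

Let $\Pi$ be the orthogonal projection of matrices along $\R A_1$. After $\Pi$ is applied, the displayed matrix is a quadratic polynomial in $y$ that is small on $Y$. A quadratic polynomial on the cube that is bounded by $\eta$ on a set of measure $\mu$ has coefficients $O(\eta\mu^{-2})$, by the Remez inequality \cite{remez}. Hence, for $|y|\leq1$,
\[
\Pi B,\qquad\Pi\big(A_2(y)-\mathsf p\,b'^T+b\,\mathsf q^T\big),\qquad s\,\Pi(b\,b'^T)\qquad\text{are small.}
\]
Since $A_1$ is close to $J$, every matrix $X$ of rank at most two satisfies $\|\Pi X\|\gg\|X\|$. So $s$ is small.

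Let $\Delta$ denote the difference between the data of $V_1$ and of $V_2$. The term $A_2$ cancels, so $\Delta\mathsf p\,b'^T-b\,\Delta\mathsf q^T$ is small for $|y|\leq1$. Choosing a unit $y$ with $b\perp\Delta\mathsf p$ shows that $\Delta\mathsf p$ and $\Delta\mathsf q$ are small. The difference of the two $6\times6$ graph matrices is therefore $\operatorname{diag}(\theta A_1,0)$ plus a small matrix, for some $\theta\in\R$.

In a reduced basis of $\Lambda$, the $v_i$ are non-proportional integer vectors of length at most $H^C$. The angle between them is thus at least $H^{-C}$, and so $|\theta|\geq H^{-C}$. On the other hand, the determinant of the difference is small, and hence so is the integer $|v_1\wedge v_2|$. It follows that $V_1\cap V_2\neq\{0\}$. By \eqref{submod} and Minkowski's theorem, this intersection contains a non-zero lattice vector of length $O(H^3)$. For this vector $\theta A_1h$ is small. Therefore $h$ is small, and so is $m=\mathsf q\cdot h+sl$.
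\end{proof}

\begin{proposition}\label{average}
For every unimodular lattice $\Lambda$, admissible $M$ and $R\geq1$,
\[
\int\alpha\big(a_Ru(M(z))\Lambda\big)^{1/2}dz\ll\alpha(\Lambda).
\]
\end{proposition}

\begin{proof}
We may take $R=2^T$ with $T$ an integer. Let $z$ be uniform on $[0,1]^6$, let $\cF_t$ be generated by the dyadic cubes of side $4^{-t}$, and let $z_t$ be the lower corner of the cube containing $z$. Put $\Lambda_t=a_{2^t}u(M(z_t))\Lambda$. We identify the rational subspaces of all these lattices, and write $|V|_t$ for the covolume in $\Lambda_t$.

The map $M_t(z')=4^t(M(z_t+4^{-t}z')-M(z_t))$ is admissible, and $\|D^2M_t\|_\infty\leq4^{-t}$. For $t'\geq t$ and $z'=4^t(z-z_t)$ we have
\begin{equation}\label{flow}
\Lambda_{t'}=u(O(1))\,a_{2^{t'-t}}\,u(M_t(z'))\Lambda_t .
\end{equation}
Hence $|V|_{t+1}\asymp|V|_t$. For $\dim V=j$, \eqref{contract} gives
\begin{equation}\label{cond}
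\E\big[|V|_{t'}^{-\gamma}\mid\cF_t\big]\ll\big(2^{-\gamma(t'-t)}+2^{(q_j\gamma-2)(t'-t)}\big)|V|_t^{-\gamma}.
\end{equation}

For $1\leq j\leq11$ choose an $\cF_t$-measurable subspace $V_t^j$ attaining $\alpha_j(\Lambda_t)$. Let $B_t^j=\{V_t^j\neq V_{t-1}^j\}$ for $t\geq1$, and let $B_0^j$ be the sure event. By considering the last change before time $T$,
\begin{equation}\label{birth}
\alpha_j(\Lambda_T)^\gamma\leq\sum_{t=0}^T\one(B_t^j)\,|V_t^j|_T^{-\gamma}.
\end{equation}
On $B_t^j$ with $t\geq1$ we have $|V_{t-1}^j|_t\ll|V_{t-1}^j|_{t-1}\leq|V_t^j|_{t-1}\ll|V_t^j|_t$. So \eqref{submod} gives
\begin{equation}\label{switch}
\one(B_t^j)\,\alpha_j(\Lambda_t)^2\ll\max_{1\leq i\leq\min(j,12-j)}\alpha_{j-i}(\Lambda_t)\alpha_{j+i}(\Lambda_t).
\end{equation}

\emph{Step 1: subcritical moments.} For $0\leq j\leq12$ put $s_j=2.01-0.02(j-6)^2$, and let $\Phi_t=\max_j\alpha_j(\Lambda_t)^{1/s_j}\geq1$. For $1\leq j\leq11$ the exponent $\gamma=1/s_j$ satisfies $\gamma<2/3$ and $q_j\gamma<2$. Since $s_j$ is strictly concave in $j$, \eqref{switch} gives $\one(B_t^j)\alpha_j(\Lambda_t)^{1/s_j}\ll\Phi_t^\theta$ for $t\geq1$, with an absolute $\theta<1$. By \eqref{cond} and \eqref{birth}, for every $T$,
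\[
\E\Phi_T\ll\alpha(\Lambda)+\sum_{t=1}^T2^{-c(T-t)}(\E\Phi_t)^\theta .
\]
Taking the maximum over a finite range of times, we obtain
\begin{equation}\label{sub}
\E\Phi_t\ll\alpha(\Lambda)\qquad(t\geq0).
\end{equation}
For $j\neq6$ we have $\alpha_j(\Lambda_t)^{1/2}\leq\Phi_t^{0.995}$, so only $j=6$ remains. We drop the superscript $j$.

\emph{Step 2: the critical moment.} Put $Y_t=|V_t|_t^{1/2}\,\E[|V_t|_T^{-1/2}\mid\cF_t]$, so that $Y_t\ll1$ by \eqref{cond}. From \eqref{birth}, \eqref{switch}, \eqref{sub} and H\"older's inequality,
\[
\E\alpha_6(\Lambda_T)^{1/2}\ll\alpha(\Lambda)+\sum_{t=1}^T\E[\Phi_t^{0.995}Y_t]\ll\alpha(\Lambda)+\alpha(\Lambda)^{0.995}\sum_{t=1}^T(\E Y_t)^{0.005}.
\]
It therefore suffices to prove that
\begin{equation}\label{rare}
\PP(Y_t\geq1/D)\ll\alpha(\Lambda)D^{-1/5},\qquad\text{where }D=2^s,\quad s=\Big\lfloor\frac{\min(t,T-t)}{14C_2+2}\Big\rfloor .
\end{equation}

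We may assume that $D$ is large. Put $t_0=t-s$ and $t_1=t_0-(14C_2+1)s\geq0$. By \eqref{sub}, outside an $\cF_{t_0}$-measurable event of probability $O(\alpha(\Lambda)D^{-1/5})$, both $\alpha(\Lambda_{t_0})$ and $\alpha(\Lambda_{t_1})$ are at most $D^{1/2}$. Fix a cube of $\cF_{t_0}$ on which this holds.

We claim that, within this cube, $V_t$ takes at most one value on $\{Y_t\geq1/D\}$. Let $V$ be such a value. We always have $|V_t|_t\ll1$, so $|V|_{t_0}\ll D^6$. A cube of $\cF_t$ has relative measure $D^{-12}$, so $\E[|V|_T^{-1/2}\mid\cF_{t_0}]\gg D^{-13}$. If there were two values, Lemma \ref{rigid} would apply to $\Lambda_{t_0}$ and $M_{t_0}$, with
\[
H=D^{14},\qquad R=2^{T-t_0},\qquad\delta=D^{-28C_2-2}.
\]
By \eqref{flow}, the resulting vector would correspond to a non-zero vector of $\Lambda_{t_1}$ of length
\[
\ll H^{C_2}\big(D^{-14C_2-1}+\delta D^{14C_2+1}\big)\ll D^{-1}.
\]
This contradicts $\alpha(\Lambda_{t_1})\leq D^{1/2}$, and the claim follows.

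For the single possible value $V$, Markov's inequality and \eqref{cond} give
\[
\PP(V_t=V\mid\cF_{t_0})\ll\E\big[|V|_t^{-2/5}\mid\cF_{t_0}\big]\ll D^{-2/5}\alpha(\Lambda_{t_0})^{2/5}\leq D^{-1/5}.
\]
This proves \eqref{rare}.
\end{proof}

\subsection{A local bound}\label{secloc}

\begin{proposition}\label{local}
Let $K\geq2$, and let $G,\psi\in C^{d+10}(\R^d)$ have derivatives of orders $1,\ldots,d+10$ bounded by $K$. Suppose that $0\leq\psi\leq1$ and that $\psi$ is supported in the unit ball. Suppose that at each point of this ball $|\nabla G|\geq1/K$, and the level surface of $G$ has five principal curvatures of modulus at least $1/K$. Let $S$ be a Bernoulli sum of order $N$, let $K^{-1}\leq\rho\leq\sqrt N$, and put $f(x)=\psi(x/\rho)\one(G(x/\rho)\leq0)$. Then, for all $x_0\in\R^d$ and $\sigma\geq0$,
\[
|\E(f-f*\kappa)(x_0+S)|\ll K^C\rho^{d-2}p,\qquad p=N^{-d/2}(1+|x_0|/\sqrt N)^{-\sigma}.
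\]
The exponent $C$ depends only on $d$, and the implied constant on $d$ and $\sigma$.
\end{proposition}

\begin{proof}
Write $a\lesssim b$ for $a\ll K^Cb$, and put $X=x_0+S$ and $\cG(x)=\rho G(x/\rho)$.

\emph{Step 1: coordinates.} Let $\lambda$ be a large power of $K$. By a partition of unity and a translation, we may assume that $\psi$ is supported in $|x|\leq1/\lambda$, that its derivatives are $\lesssim1$, and that the lower bounds on $G$ hold at $0$. Put $\mathcal B=\{|x|\leq2/\lambda\}$. We may also assume that $\rho$ exceeds any fixed power of $K$, since otherwise \eqref{dens} gives the result.

Choose principal directions $\be_1,\ldots,\be_5$ at $0$ for the five curvatures, scaled so that the matrix $J=(D^2G(0)[\be_i,\be_j])$ is diagonal with entries $\pm1$. Put $\be_6=\nabla G(0)/|\nabla G(0)|^2$. For each matrix $E_i$ of $S$, choose a $d\times6$ matrix $F_i$ whose columns lie in $E_i\Z^d$ and are within $O(1)$ of $\lambda\be_1,\ldots,\lambda\be_6$. Then
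\begin{equation}\label{FE}
|F_i^T\xi|_\Z\lesssim|E_i^T\xi|_\Z .
\end{equation}
For any two of these matrices, $F$ and $F'$, define scalars $\nu_F,\nu_{F'}$, vectors $b,b'\in\R^5$ and a $5\times5$ matrix $\cA$, all functions of $x$, by
\[
F^T\nabla G=\nu_F\binom b1,\qquad F'^T\nabla G=\nu_{F'}\binom{b'}1,\qquad\cA=(I,-b)F^T(D^2G)F'(I,-b')^T.
\]
On $|x|\leq\lambda^{-1/2}$, up to errors $O(K^C\lambda^{-1/2})$ with $C$ independent of $\lambda$, we have $\nu_F/\lambda=1$, $b=0$, $(\partial_{\be_j}b)_{j\leq5}=J$ and $\cA/\lambda^2=J$. The same holds for $\nu_{F'}$ and $b'$.

Let $x''$ be the component of $x$ orthogonal to $\be_1,\ldots,\be_6$. By the inverse function theorem, $(G,y,x'')$ with $y=b(x)$ are coordinates on a coordinate box containing $2\mathcal B$. The coordinate map and its inverse have first and second derivatives $\lesssim1$. For fixed $G$ and $x''$, if $\lambda$ is large enough,
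\begin{equation}\label{near}
\|\lambda^{-2}\cA-J\|\leq\epsilon_0/10,\qquad\|\partial b'/\partial y-I\|\leq\epsilon_0/10 .
\end{equation}

\emph{Step 2: frequency decomposition.} The function $Q_1(a)=\E\psi(X/\rho)\one(\cG(X)\leq a)$ is non-decreasing. Let $Q_2(a)$ be the same quantity with the law of $X$ convolved with $\kappa$. By \eqref{dens}, $Q_2$ has Lipschitz constant $\lesssim p\rho^{d-1}$. Let $\chi$ be an even Schwartz probability density with spectrum in $[-1,1]$, and let $\chi_\rho(s)=\rho\chi(\rho s)$. Esseen's smoothing inequality gives
\[
\|Q_1-Q_2\|_\infty\lesssim\|(Q_1-Q_2)*\chi_\rho\|_\infty+p\rho^{d-2}.
\]
The hypotheses are unchanged when a constant is added to $G$, so it suffices to bound the convolution at $0$. This amounts to replacing $\one(\cG\leq0)$ by $\int_{\rho\cG}^\infty\chi$ in the definition of $f$.

A dyadic partition of the spectrum gives
\[
\int_{\rho s}^\infty\chi=\Psi_0(T_0s)+\sum_{T_0\leq T\leq\rho}\Psi_T(Ts),
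\]
where $T$ runs over powers of two. The function $\Psi_0$ and its derivatives are uniformly bounded, and its spectrum lies in $[-2,2]$. The $\Psi_T$ form a bounded set of Schwartz functions with spectra in $1\leq|t|\leq4$. We take $T_0\asymp1/K$ so small that $\hat\kappa=1$ on a neighbourhood of $|\xi|\leq2T_0\|\nabla G\|_\infty$. Put
\[
f_0(x)=\psi(x/\rho)\Psi_0(T_0\cG(x)),\qquad f_T(x)=\psi(x/\rho)\Psi_T(T\cG(x)).
\]

The number $f_0(x-v)$ is the value at $\epsilon=1/\rho$ of
\[
\psi(x/\rho-\epsilon v)\,\Psi_0\Big(T_0\cG(x)-T_0\int_0^1\nabla G(x/\rho-s\epsilon v)\cdot v\,ds\Big).
\]
Expand this to second order at $\epsilon=0$. The remainder is $\lesssim\rho^{-3}(1+|v|)^6$. As a function of $v$, the Taylor polynomial has spectrum where $\hat\kappa=1$, so its integral against $\kappa$ is its value at $v=0$, namely $f_0(x)$. Thus $|f_0-f_0*\kappa|\lesssim\rho^{-3}$. For $|x|\geq2\rho$ the same difference is $O(|x|^{-\sigma-d-3})$. By \eqref{dens}, the contribution of $f_0$ is $\lesssim p\rho^{d-3}$.

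We shall prove that
\begin{equation}\label{pieces}
|\E f_T(X)|\lesssim\begin{cases}p\rho^{d-2.1},&T_0\leq T\leq\rho^{1/2},\\ p\rho^{d-2}(T/\rho)^{1/2},&\rho^{1/2}<T\leq\rho.\end{cases}
\end{equation}
Integrating over shifts of $x_0$ gives the same bounds for $f_T*\kappa$. Summing over $T$ then proves the proposition.

\emph{Step 3: the range $T\leq\rho^{1/2}$.} Here the classical Fourier argument of \cite{esseen,matthes} suffices. We have
\[
\hat f_T(\xi)=\rho^d\iint\psi(x)\hat\Psi_T(t)\,e\big(T\rho\,[tG(x)-\xi\cdot x/T]\big)\,dt\,dx .
\]
Partition smoothly into cubes of side $(T\rho)^{-1/2}$. On each rescaled cube the phase is linear, up to a function with derivatives $\lesssim1$. Integration by parts gives
\[
|\hat f_T(\xi)|\lesssim\rho^d\iint\big(1+\sqrt{T\rho}\,|G|\big)^{-2}\big(1+\sqrt{\rho/T}\,|\xi-Tt\nabla G|\big)^{-d-8}dt\,dx,
\]
where the integral is over $x\in\mathcal B$ and $\frac12\leq|t|\leq5$. By \eqref{chf}, $|\phi(\xi)|\leq N^{-1}\sum_i\exp(-cN|E_i^T\xi|_\Z^2)$. Since $1\leq\rho/T\leq N$, the triangle inequality for $|\cdot|_\Z$ and \eqref{FE} give
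\[
|\E f_T(X)|\leq\int|\hat f_T\phi|\lesssim\frac{\rho^d}{N^{d/2}}\max_i\iint\big(1+\sqrt{T\rho}\,|G|\big)^{-2}\big(1+\sqrt{\rho/T}\,|TtF_i^T\nabla G|_\Z\big)^{-7}dt\,dx .
\]
By Step 1 we may use $(G,\,tF_i^T\nabla G,\,x'')$ as variables of integration. The double integral is then $\lesssim(T\rho)^{-1/2}(T/\rho)^3\leq\rho^{-9/4}$. Also, \eqref{dens} gives $|\E f_T(X)|\ll\rho^dN^{-d/2}(1+|x_0|/\sqrt N)^{-20\sigma}$. The geometric mean of the two bounds, with weights $19/20$ and $1/20$, gives the first case of \eqref{pieces}.

\emph{Step 4: symmetrisation for $T>\rho^{1/2}$.} Put
\[
L=(\rho^2/T)^{1/3},\qquad U=\rho/L^2,\qquad\theta=T/\rho=U/L,
\]
so that $\rho^{1/3}\leq L\leq\rho^{1/2}$ and $U\geq1$. Let $\chi_1$ be a smooth cut-off equal to $1$ on $[-1,1]$. As $T/U\geq\rho^{1/2}$, multiplying $\Psi_T(T\cG)$ by $\chi_1(U\cG)$ changes it by $O(\rho^{-3})$. Hence
\begin{equation}\label{osc}
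|\E f_T(X)|\ll p\rho^{d-3}+\int_{1\leq|t|\leq4}\big|\E\,\psi(X/\rho)\chi_1(U\cG(X))e(Tt\cG(X))\big|\,dt .
\end{equation}
Split $S=S_1+S_2+S_3$, where $S_1$ and $S_2$ have order $N_1=\lceil L^2\rceil$, and condition on $x=(x_0+S_3)/\rho$. The sum $S_3$ has order at least $N/2$. If $x\notin\mathcal B$, the integrand vanishes unless $|S_1+S_2|\geq\rho/\lambda$. By Lemma \ref{bern}, this case contributes $O(p\rho^{d-3})$.

For $x\in\mathcal B$ put $\nu=\nabla G(x)$, $H=D^2G(x)$, $v=(S_1+S_2)/L$ and $s=U(\rho G(x)+L\nu\cdot v)$. Up to a factor of modulus one that depends only on $x$ and $t$, the integrand is
\[
a(v,s)\,e\big(TtL\,\nu\cdot v+\tfrac12\theta tL^2H[v,v]\big),\qquad a(v,s)=\psi(x+Lv/\rho)\,\chi_1(s+r_2(v))\,e(tr_3(v)).
\]
Here $r_2$ and $r_3$ are the Taylor remainders of $U\cG$ after the linear term and of $T\cG$ after the quadratic term. Because $UL^2/\rho=TL^3/\rho^2=1$, we have $|r_2|\lesssim|v|^2$, and the derivatives of $r_2,r_3$ up to order $d+2$ are $\lesssim(1+|v|)^3$.

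Partition $a$ smoothly into pieces of unit size, centred at $(\mathbf j,i)\in\Z^d\times\Z$. A piece contributes only if $|i|$ and $\rho|G(x)|/L$ are both $\lesssim(1+|\mathbf j|)^2$. On its support, one of the events $A_1,A_2$ occurs, where $A_r=\{|S_r|\geq L(|\mathbf j|-C)/2\}$. We may therefore multiply the piece by $\one(A_1)+\one(A_1^c)\one(A_2)$. Next, write the piece as $e^{-\pi(s-i)^2}$ times a Fourier integral in $(v,s)$ of total mass $\lesssim(1+|\mathbf j|)^C$. We are left with expressions
\[
I=\E\big[g_1(S_1)g_2(S_2)\,e^{-\pi(U\nu\cdot(S_1+S_2)-s_0)^2}\,e(\theta tH[S_1,S_2])\big],
\]
in which $|g_1|,|g_2|\leq1$ and one of $g_1(S_1),g_2(S_2)$ has $L^2$ norm $O(e^{-c|\mathbf j|^2})$. By symmetry we treat the case in which it is the second.

Apply the Cauchy--Schwarz inequality in $S_2$ and expand the square, using an independent copy $S_1'$ of $S_1$. Put $\tilde S=S_1-S_1'$ and $\gamma(s)=e^{-\pi s^2/2}$. The two Gaussian factors combine into $\gamma(U\nu\cdot\tilde S)e^{-2\pi(U\nu\cdot S_2-s_1)^2}$, where $s_1$ does not depend on $S_2$. Expanding the last factor as a Fourier integral gives $|I|\ll e^{-c|\mathbf j|^2}\Xi^{1/2}$, where
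\[
\Xi=\E\Big[\gamma(U\nu\cdot\tilde S)\int\gamma(s)\,|\phi_2(\theta tH\tilde S+sU\nu)|\,ds\Big]
\]
and $\phi_r$ is the characteristic function of $S_r$. On summing over the pieces, the conditional expectation in \eqref{osc} is
\begin{equation}\label{condexp}
\lesssim(1+\rho|G(x)|/L)^{-2}\,\Xi^{1/2},
\end{equation}
plus the same term with $S_1$ and $S_2$ interchanged.

\emph{Step 5: comparison with a lattice.} Take $L_0=K^{-C}L$ with $C$ large, and put
\[
P_F(\xi)=\sum_{\bk\in\Z^6}e^{-\pi L_0^2|\bk+F^T\xi|^2}=L_0^{-6}\sum_{\bh\in\Z^6}e^{-\pi|\bh|^2/L_0^2}\,e(\xi\cdot F\bh).
\]
By \eqref{chf} and \eqref{FE}, $|\phi_r|\leq\prod P_{F_i}^{1/N_1}$, the product being over the indices of $S_r$. Let
\[
\Phi_F(w)=\gamma(U\nu\cdot w)\int\gamma(s)P_F(\theta tHw+sU\nu)\,ds .
\]
By H\"older's inequality, $\Xi$ is at most the geometric mean of the numbers $\E\Phi_F(\tilde S)$. The second formula for $P_F$ shows that $\Phi_F$ is the Fourier transform of a finite positive measure $\pi_F$. Hence $\E\Phi_F(\tilde S)=\int|\phi_1|^2d\pi_F$. By H\"older's inequality again, this is at most the geometric mean, over the matrices $F'$ of $S_1$, of
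\[
\Xi_{F,F'}=\int P_{F'}\,d\pi_F=L_0^{-6}\sum_{\bh,\bk}\int e^{-\pi|\bh|^2/L_0^2}\,\gamma(U\nu\cdot F'\bh)\,\gamma(s)\,e^{-\pi L_0^2|\mathbf r|^2}ds,
\]
where $\mathbf r=\bk+\theta tF^THF'\bh+sUF^T\nu$. Therefore $\Xi^{1/2}$ is at most the arithmetic mean of the $\Xi_{F,F'}^{1/2}$. The pairs do not depend on $(t,x)$, so we may now fix one pair $F,F'$.

Write $\bh=(h,l)$ and $\bk=(k,-m)$. Then $\nu\cdot F'\bh=\nu_{F'}(l+b'\cdot h)$. The matrix $(I,-b)$ annihilates $F^T\nu$. Applying it to $\mathbf r$, and reading off the last coordinate of $\mathbf r$, we get
\[
|k+mb+\theta t\cA h|\lesssim|\mathbf r|+\theta|l+b'\cdot h|,\qquad|m|\lesssim|\mathbf r|+\theta|\bh|+U|s|.
\]
Since $\theta L=U$, the integrand is at most $\exp(-K^{-C}(|\mathbf v|^2+L^2\mathbf r_6^2))$, where
\[
\mathbf v=\big(h/L,\ m/U,\ L(k+mb+\theta t\cA h),\ U(l+b'\cdot h)\big).
\]
These vectors form a unimodular lattice $\Lambda(t,x)$. As $\partial\mathbf r_6/\partial s=U\nu_F$, integrating in $s$ and summing gives
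\begin{equation}\label{Xi}
\Xi_{F,F'}\lesssim L^{-7}U^{-1}\alpha(\Lambda(t,x)).
\end{equation}

\emph{Step 6: averaging.} Moving $x$ by $O(1/\rho)$ changes $\Lambda(t,x)$ by a map $u(M)$ with $\|M\|\lesssim LU/\rho\leq1$. It also changes $1+\rho|G|/L$ by a factor $\lesssim1$. By \eqref{dens} for $S_3$, the expectation over $x$ is thus controlled by $p\rho^d\int_{2\mathcal B}dx$. From \eqref{osc}, \eqref{condexp} and \eqref{Xi},
\begin{equation}\label{final}
|\E f_T(X)|\lesssim p\rho^{d-3}+\frac{p\rho^d}{L^{7/2}U^{1/2}}\max_{F,F'}\int_{2\mathcal B}\int_{1\leq|t|\leq4}\frac{\alpha(\Lambda(t,x))^{1/2}}{(1+\rho|G(x)|/L)^2}\,dt\,dx .
\end{equation}

Use the coordinates of Step 1 and fix $G$ and $x''$. Tile the range of $(t,y)$ by cells
\[
t=t_0+\theta\lambda^{-2}\beta,\qquad y=y_0+\theta\tau y',\qquad z=(\beta,y')\in[0,1]^6,
\]
where $\tau=K^{-C}$. By \eqref{near}, if $\tau$ is small enough, the map
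\[
M(z)=\Big(\frac{t\cA(y)-t_0\cA(y_0)}\theta,\ y',\ \frac{b'(y)-b'(y_0)}{\theta\tau}\Big)
\]
is admissible. Let $\Lambda_0$ be the unimodular lattice of vectors
\[
\big(\theta h,\ m,\ \theta^{-1}(k+my_0)+t_0\cA(y_0)h,\ l+b'(y_0)\cdot h\big),\qquad(h,m,k,l)\in\Z^{12},
\]
and let $d_\tau(h,m,k,l)=(h,\tau m,k,l/\tau)$. Direct substitution shows that, on the cell,
\[
\Lambda(t,x)=d_\tau^{-1}a_Uu(M(z))\,d_\tau\Lambda_0 .
\]
If a vector of $\Lambda_0$ has length less than $K^{-C}$, with $C$ large, then in turn $m=0$, $k=0$, $h=0$ and $l=0$. Hence $\alpha(d_\tau\Lambda_0)\lesssim1$. By Proposition \ref{average}, the mean of $\alpha(\Lambda(t,x))^{1/2}$ over each cell is $\lesssim1$.

The integral in \eqref{final} is therefore $\lesssim L/\rho$. Since $\rho^{d-1}L^{-5/2}U^{-1/2}=\rho^{d-2}(T/\rho)^{1/2}$, this proves the second case of \eqref{pieces}.
\end{proof}

\subsection{Approximation theorems for polynomial $P$}\label{secthm}

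Let $P(w)=P_0(1+|w|)^{P_0}$, where $P_0\geq1$. Let $\mathcal S$ be a possibly empty union of at most $P_0$ affine subspaces of codimension at least three, and put $\delta(w)=\min(1,\operatorname{dist}(w,\mathcal S))$. In most examples $\mathcal S=\{0\}$.

A Borel function $g:\R^d\to[-\infty,\infty]$ belongs to the class $\mathcal C_P^j(R)$ if, for some such $\mathcal S$, it is finite and of class $C^{d+10}$ on $\{|w|<R\}\setminus\mathcal S$, and at each point $w$ of this set:
\begin{enumerate}
\item[(a)] $\nabla g(w)\neq0$ and $\|D^ig(w)\|\leq P(w)\delta(w)^{1-i}|\nabla g(w)|$ for $2\leq i\leq d+10$;
\item[(b)] the level surface of $g$ through $w$ has at least $j$ principal curvatures of modulus at least $1/(P(w)\delta(w))$.
\end{enumerate}
The curvatures may have either sign, and the level surfaces may be unbounded. Clearly $\mathcal C_P^j(\infty)\subset\mathcal C_P^j(R)$.

By homogeneity, a norm lies in some $\mathcal C_P^j(\infty)$ if it is smooth away from $0$ and its unit sphere has $j$ non-zero principal curvatures everywhere. A smooth even $g$ with $D^2g\geq cI$ and derivatives of polynomial growth lies in some $\mathcal C_P^{d-1}(\infty)$. Indeed, $|\nabla g(w)|/|w|$ then lies between $c$ and a polynomial, and every curvature has modulus at least $c/|\nabla g|$.

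\begin{theorem}\label{main}
Let $X_1,\ldots,X_n$ be independent and centred, with $\mathrm{Cov}(\bW)=I$, and let $g\in\mathcal C_P^5(\ell_n^{-1/4})$. Then
\begin{equation}\label{edge}
\sup_{z\in\R}\big|\PP(g(\bW)\leq z)-\mu_n\{g\leq z\}\big|\leq C(d,P_0)\,\ell_n .
\end{equation}
If $g$ is also even, then
\[
\sup_{z\in\R}\big|\PP(g(\bW)\leq z)-\PP(g(\bZ)\leq z)\big|\leq\frac{C(d,P_0)}{n^2}\sum_{i=1}^n\E|X_i|^4 .
\]
\end{theorem}

\begin{proof}
The correction term in $\mu_n$ is odd, so it suffices to prove \eqref{edge}. Constants may now depend on $P_0$. After regrouping the summands, \eqref{norm} holds, $n$ is large, and $g\in\mathcal C_P^5(R)$ with $R\asymp n^{1/4}$. Put $f(x)=\one(g(x/\sqrt n)\leq z)$. By Lemma \ref{smooth}, we must show that $\E(f-f*\kappa)(\sqrt n\bW)=O(n^{-1})$.

Apply Lemma \ref{decomp} to the $X_i$. Shrink $\Omega$ by requiring also that all the copies $X_i',X_i''$ have length at most $\sqrt n$. Then $\PP(\Omega^c)\ll n^{-1}$, and on $\Omega$ we have $\sqrt n\bW=S_0+S$ with $S_0=\E[\sqrt n\bW\mid\mathcal H]$. The inequalities of Jensen and Rosenthal, together with \eqref{norm}, give for $\sigma\geq4$
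\[
\E\,\one_\Omega|S_0/\sqrt n|^\sigma\leq\E\Big|n^{-1/2}\sum_iX_i\one(|X_i|\leq\sqrt n)\Big|^\sigma\ll1 .
\]
Consequently
\begin{equation}\label{weight}
\E\,\one_\Omega\,N^{-d/2}\big(1+|S_0-\sqrt nw|/\sqrt N\big)^{-\sigma}\ll n^{-d/2}(1+|w|)^{-\sigma}.
\end{equation}

For small $c$, the function $\eta(w)=c\,\delta(w)/P(w)$ has a small Lipschitz constant. So there is a Whitney partition of unity $\sum_\iota\psi_\iota((w-w_\iota)/\eta_\iota)=1$ on $\R^d\setminus\mathcal S$, with $\eta_\iota=\eta(w_\iota)$. Here the $\psi_\iota\geq0$ are supported in the unit ball and have uniformly bounded derivatives, and the balls $B(w_\iota,\eta_\iota)$ have bounded overlap. Decompose $f$ accordingly.

The terms with $\delta(w_\iota)<n^{-1/2}$ or $|w_\iota|>R-1$, together with the part of $f$ on $\sqrt n\mathcal S$, add up to a function between $0$ and $1$. In the variable $w=x/\sqrt n$, it is supported where $\delta(w)\leq2n^{-1/2}$ or $|w|\geq R-2$. By \eqref{dens} and \eqref{weight}, its contribution on $\Omega$ is $O(n^{-3/2})$.

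For every other $\iota$, condition (a) with $i=2$ shows that $|\nabla g|$ varies by a bounded factor on $B(w_\iota,2\eta_\iota)$. Put
\[
G(x)=\frac{g(w_\iota+\eta_\iota x)-z}{\eta_\iota|\nabla g(w_\iota)|},\qquad|x|\leq2,
\]
and extend $G$ to $\R^d$ by smoothly cutting off $G-G(0)$ outside $|x|\leq3/2$. By (a) and (b), Proposition \ref{local} applies conditionally on $\mathcal H$, with $K\ll P(w_\iota)^2$, $\rho=\eta_\iota\sqrt n$ and $x_0=S_0-\sqrt nw_\iota$. By \eqref{weight}, these terms contribute
\[
\ll\frac1n\sum_\iota P(w_\iota)^C\eta_\iota^{d-2}(1+|w_\iota|)^{-\sigma}\ll\frac1n\int\frac{P(w)^{C+2}}{\delta(w)^2(1+|w|)^\sigma}\,dw .
\]
The exponent $C$ does not depend on $\sigma$, and $\mathcal S$ has codimension at least three. So the integral is bounded when $\sigma$ is large.
\end{proof}

As in \cite[Section 2.3]{gr}, evenness can be relaxed. Put
\[
\Delta(g)=\sup_z\E\big[(1+|\bZ|)^3\,|\one(g(\bZ)\leq z)-\one(g(-\bZ)\leq z)|\big].
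\]

\begin{corollary}\label{almost}
For $g\in\mathcal C_P^5(\ell_n^{-1/4})$,
\[
\sup_z|\PP(g(\bW)\leq z)-\PP(g(\bZ)\leq z)|\leq C(d,P_0)\big(\ell_n+\ell_n^{1/2}\Delta(g)\big).
\]
\end{corollary}

\begin{proof}
The correction term in $\mu_n$ is odd and is $O(\ell_n^{1/2}(1+|w|)^3\varphi(w))$. Apply \eqref{edge}.
\end{proof}

\subsection{The curvature condition cannot be relaxed}\label{secsharp}

Let the $X_i$ be uniform on $\{-1,1\}^d$, so that $\ell_n=d^2/n$. Then $|\bW|^2$ takes values in $n^{-1}\Z$ and has an atom of mass at least $c/n$. So the order of the bound in Theorem \ref{main} is optimal. To show that the number of curvatures is also optimal, we transfer to a paraboloid the classical irregularity of sums of four squares (see \cite{walfisz}).

\begin{theorem}\label{sharp}
For each $d\geq5$ there are $P$ and an even $g\in\mathcal C_P^4(\infty)$ such that, for these $X_i$ and infinitely many $n$,
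\[
\sup_z|\PP(g(\bW)\leq z)-\PP(g(\bZ)\leq z)|\geq c\,\frac{\log\log n}n .
\]
\end{theorem}

\begin{proof}
Let $\chi$ be the convolution of $|t|$ with a smooth even probability density that is supported in $[-\frac12,\frac12]$ and positive at $0$. Then $\chi$ is convex, $\chi(t)=|t|$ for $|t|\geq\frac12$, $\chi'$ vanishes only at $0$, and $\chi''(0)>0$. Hence the symmetric convex body
\[
\{(w',w_5)\in\R^4\times\R:\ |w'|^2+\chi(w_5)\leq1\}
\]
has a smooth boundary with four positive principal curvatures. Let $g(w)$ be its norm evaluated at $(w_1,\ldots,w_5)$, and let $\mathcal S=\{g=0\}$. Then $g\in\mathcal C_P^4(\infty)$ for some $P$, and $g(\bZ)$ has no atoms.

Let $Q$ be the product of the first several odd primes, and let $n=4Q^2$. Suppose that $j\leq Q/2$ is odd and positive, and that $m\in\Z^4$ satisfies $|m|^2=Qj$. Then the point $(m,Q-j)/Q$ lies on the boundary of the body. By Stirling's formula, $(W_1,\ldots,W_5)$ equals this point with probability $\gg Q^{-5}$. By Jacobi's four-square theorem and Mertens' theorem, the number of such $m$ is
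\[
8\sum_{a\mid Qj}a\geq8jQ\prod_{p\mid Q}(1+1/p)\gg jQ\log\log Q .
\]
Summing over $j$ gives $\PP(g(\bW)=1)\gg Q^{-2}\log\log Q$.
\end{proof}

\section{Application to rank statistics, power divergence statistics and lattice points}\label{secapp}

\subsection{Statistics of Friedman type}

For the rank vectors \eqref{ranks} we have $|X_i|^2=r-1$, so $\ell_n=(r-1)^2/n$. Let $\Phi$ be smooth and even, with $\inf\Phi''>0$ and derivatives of polynomial growth. An example is $\Phi(t)=t^2+t^4$, which gives extra weight to an outlying treatment. Theorem \ref{main}, applied on the hyperplane $\sum w_j=0$, gives the following.

\begin{corollary}
Let $r\geq7$, and let $(Z_1,\ldots,Z_r)$ be standard normal on this hyperplane. Then
\[
\sup_z\Big|\PP\Big(\sum_{j=1}^r\Phi(W_j)\leq z\Big)-\PP\Big(\sum_{j=1}^r\Phi(Z_j)\leq z\Big)\Big|\leq\frac{C(r,\Phi)}n .
\]
\end{corollary}

\subsection{The power divergence family}

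Put $p_*=\min_jp_j$. When $\lambda\leq-1$ and a cell is empty, \eqref{pd} is read as $+\infty$.

\begin{corollary}\label{corpd}
For $r\geq7$ and every $\lambda\in\R$,
\[
\sup_z\big|\PP(T_\lambda\leq z)-\PP(\chi^2_{(r-1)}\leq z)\big|\leq\frac{C(r,\lambda)}{np_*}.
\]
\end{corollary}

\begin{proof}
Constants depend on $r$ and $\lambda$. We may assume that $\epsilon=(np_*)^{-1/2}$ is small. Here $\ell_n=n^{-1}\sum_j(1-p_j)^2/p_j\asymp\epsilon^2$. On the hyperplane $\sum\sqrt{p_j}\,w_j=0$ we have $T_\lambda=g(\bW)$, where
\[
g(w)=\sum_{j=1}^rnp_j\,\phi_\lambda\Big(\frac{w_j}{\sqrt{np_j}}\Big),\qquad\phi_\lambda(x)=\frac{2[(1+x)^{\lambda+1}-1-(\lambda+1)x]}{\lambda(\lambda+1)},
\]
and $g=\infty$ where this is undefined. On the ball $|w|\leq c/\epsilon$ we have $I\leq D^2g\leq3I$, and the higher derivatives are bounded. Since $\nabla g(0)=0$, it follows that $g\in\mathcal C_P^5(\ell_n^{-1/4})$ with a fixed $P$.

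On the same ball $g(w)=|w|^2+\epsilon q(w)+O(\epsilon^2|w|^4)$, where $q$ is a cubic form with bounded coefficients. For $0<z\leq c'/\epsilon^2$, the part of $\{g\leq z\}$ in the ball is star-shaped, with radial function
\[
\sqrt z-\tfrac12\epsilon z\,q(\vartheta)+O(\epsilon^2z^{3/2}),\qquad|\vartheta|=1 .
\]
Since $q$ is odd, integration in polar coordinates gives $\PP(g(\bZ)\leq z)=\PP(|\bZ|^2\leq z)+O(\epsilon^2)$. It also bounds the expectation defining $\Delta(g)$ by $O(\epsilon)$. For larger $z$, both estimates follow from the Gaussian tail. Now apply Corollary \ref{almost}.
\end{proof}

\subsection{Lattice points}

For a smooth convex body of positive curvature, Guo \cite{guo} bounded the lattice point remainder by $O(R^{d-2+\beta})$, with $\beta=(d^2+3d+8)/(d^3+d^2+5d+4)$ for $d\geq4$. He records the conjecture that $\beta=0$ is admissible for $d\geq5$, as G\"otze \cite{g04} proved for ellipsoids. Our local bound gives this for $d\geq6$.

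\begin{corollary}
Let $\mathcal K\subset\R^d$ be a compact domain with smooth boundary, having at least five non-zero principal curvatures at each boundary point. Then
\[
\#(R\mathcal K\cap\Z^d)=\operatorname{vol}(\mathcal K)R^d+O_{\mathcal K}(R^{d-2}),\qquad R\geq1 .
\]
\end{corollary}

\begin{proof}
The indicator $f$ of $R\mathcal K$ is a sum of boundedly many translates of functions as in Proposition \ref{local}, with $\rho\asymp R$. For pieces away from the boundary, take any permitted $G$ that is negative on the unit ball. Take $E_i=I$ and an even $N\asymp R^2$, so that $S\in\Z^d$, and sum the bound over $x_0\in\Z^d$ with $\sigma=d+1$. This gives $\sum_{x\in\Z^d}(f-f*\kappa)(x)=O(R^{d-2})$. By Poisson summation, $\sum_{x\in\Z^d}(f*\kappa)(x)=\int f$.
\end{proof}

\begin{remark}
\begin{enumerate}
\item Compared with \cite{gr}, Theorem \ref{main} needs no smoothness of the test function and only four moments. In return it needs curvature and more derivatives of $g$, and its constant is not explicit.
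\item Theorem \ref{sharp} concerns the whole class. Particular functions with four curvatures can still have rate $n^{-1}$, as definite quadratic forms in five variables do \cite{gz}. We do not claim that the condition $r\geq7$ in Corollary \ref{corpd} is sharp, and we do not determine the worst rate over $\mathcal C_P^4(\infty)$.
\end{enumerate}
\end{remark}

\begin{thebibliography}{99}
\bibitem{assyl} Assylbekov, Zh. Convergence rate of multinomial goodness-of-fit statistics to chi-square distribution. \emph{Hiroshima Math. J.} \textbf{40} (2010), 115--131.
\bibitem{bg} Bentkus, V. and G\"otze, F. Uniform rates of convergence in the CLT for quadratic forms in multidimensional spaces. \emph{Probab. Theory Related Fields} \textbf{109} (1997), 367--416.
\bibitem{remez} Brudnyi, Yu. A. and Ganzburg, M. I. On an extremal problem for polynomials in $n$ variables. \emph{Math. USSR Izv.} \textbf{7} (1973), 345--356.
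\bibitem{bghm} Buterus, P., G\"otze, F., Hille, T. and Margulis, G. Distribution of values of quadratic forms at integral points. \emph{Invent. Math.} \textbf{227} (2022), 857--961.
\bibitem{cassels} Cassels, J. W. S. \emph{An Introduction to the Geometry of Numbers.} Springer, 1959.
\bibitem{cr} Cressie, N. and Read, T. R. C. Multinomial goodness-of-fit tests. \emph{J. Roy. Statist. Soc. B} \textbf{46} (1984), 440--464.
\bibitem{emm} Eskin, A., Margulis, G. and Mozes, S. Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture. \emph{Ann. of Math.} \textbf{147} (1998), 93--141.
\bibitem{esseen} Esseen, C.-G. Fourier analysis of distribution functions. \emph{Acta Math.} \textbf{77} (1945), 1--125.
\bibitem{gaunt20} Gaunt, R. E. Stein's method for functions of multivariate normal random variables. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{56} (2020), 1484--1513.
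\bibitem{gaunt22} Gaunt, R. E. Bounds for the chi-square approximation of the power divergence family of statistics. arXiv:2107.00535.
\bibitem{gr} Gaunt, R. E. and Reinert, G. The rate of convergence of some asymptotically chi-square distributed statistics by Stein's method. arXiv:1603.01889.
\bibitem{gr23} Gaunt, R. E. and Reinert, G. Bounds for the chi-square approximation of Friedman's statistic by Stein's method. \emph{Bernoulli} \textbf{29} (2023), 2008--2034.
\bibitem{gs} Gaunt, R. E. and Sutcliffe, H. Improved bounds in Stein's method for functions of multivariate normal random vectors. arXiv:2209.09495.
\bibitem{g79} G\"otze, F. Asymptotic expansions for bivariate von Mises functionals. \emph{Z. Wahrsch. Verw. Gebiete} \textbf{50} (1979), 333--355.
\bibitem{g04} G\"otze, F. Lattice point problems and values of quadratic forms. \emph{Invent. Math.} \textbf{157} (2004), 195--226.
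\bibitem{gz} G\"otze, F. and Zaitsev, A. Yu. Explicit rates of approximation in the CLT for quadratic forms. \emph{Ann. Probab.} \textbf{42} (2014), 354--397.
\bibitem{guo} Guo, J. On lattice points in large convex bodies. arXiv:1007.4284.
\bibitem{matthes} Matthes, T. K. The multivariate central limit theorem for regular convex sets. \emph{Ann. Probab.} \textbf{3} (1975), 503--515.
\bibitem{pu} Puchkin, N. and Ulyanov, V. Inference via randomized test statistics. arXiv:2112.06583.
\bibitem{uz} Ulyanov, V. V. and Zubov, V. N. Refinement on the convergence of one family of goodness-of-fit statistics to chi-squared distribution. \emph{Hiroshima Math. J.} \textbf{39} (2009), 133--161.
\bibitem{walfisz} Walfisz, A. \emph{Gitterpunkte in mehrdimensionalen Kugeln.} PWN, Warsaw, 1957.
\end{thebibliography}
\end{document}
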